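\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{mathrsfs}
\usepackage[margin=1.0in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Ln}{\mathscr{L}}
\newcommand{\Mn}{\mathscr{M}}
\newcommand{\Nn}{\mathscr{N}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bB}{\mathbf{B}}

\begin{document}

\title[Superpolynomial subset partition graphs]{Subset partition graphs of diameter $n^{\Omega(\sqrt{\log\log n})}$ with dimension reduction, strong adjacency, and endpoint count}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
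We build subset partition graphs on $n$ symbols that have dimension reduction, strong adjacency, and endpoint count, and whose diameter is $n^{\Omega(\sqrt{\log\log n})}$. We also show that if one step may exchange up to $n/m$ symbols, then the largest possible diameter, over all $n$, is $m^{\Theta(\log m)}$. For such steps the quasi-polynomial bound of Kalai and Kleitman is therefore sharp up to the constant in the exponent.
\end{abstract}

\maketitle

\section{Introduction}

The simplex method walks along the edges of a polyhedron, so no pivot rule can be faster than the diameter of the graph allows. Hirsch conjectured that a $d$-polytope with $n$ facets has diameter at most $n-d$, and Santos~\cite{SantosCounter} gave a counterexample. The weaker Polynomial Hirsch Conjecture asks for a bound that is polynomial in $n$ and $d$.

The two classical upper bounds are $2^{d-3}n$, due to Larman~\cite{Larman}, and $n^{1+\log d}$, due to Kalai and Kleitman~\cite{KK}. (Throughout, $\log$ is to base $2$.) The second has been refined by Todd~\cite{Todd} and most recently by Liu, Ge, and Ye~\cite{LGY}, but for $n=2d$ it is still of the form $n^{\Theta(\log n)}$.

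These arguments use very little geometry, which has led to a study of combinatorial abstractions going back to Adler and Dantzig~\cite{AD}. Eisenbrand, H\"ahnle, Razborov, and Rothvo\ss~\cite{EHRR} introduced connected layer families, proved bounds of both types for them, and constructed families of length $\Omega(n^2/\log n)$. See~\cite{BM} for recent sharpenings of the upper bounds. The Polymath~3 project~\cite{Polymath} asked whether the length is always polynomial, and H\"ahnle conjectured that it is at most $d(n-1)$; see~\cite[Section~3]{SantosSurvey}.

Kim~\cite{Kim} introduced subset partition graphs in order to impose further properties of polytopes, and showed that the Kalai--Kleitman bound holds for them under dimension reduction. Without dimension reduction their diameter can be exponential~\cite{Haehnle}. Bogart and Kim~\cite{BK} proved that diameter $\Omega(n^2/\log n)$ is compatible with dimension reduction, strong adjacency, and endpoint count together.

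Chen and Wiebe~\cite{CW} record that OpenAI has reported a family of polytopes whose diameter grows faster than any fixed power of the number of facets. Such polytopes would give subset partition graphs of superpolynomial diameter with all three properties, so priority for superpolynomial growth as such belongs to that work. We know it only through the account in~\cite{CW}, which gives neither a rate nor a method, and nothing below depends on it.

This paper proves two quantitative results. The first, Theorem~\ref{thm:main}, replaces the bound of Bogart and Kim by
\[
n^{\frac1{30}\sqrt{\log\log n}}
\]
for all large $n$, with the same three properties. As far as we know, this is the first explicit superpolynomial rate for subset partition graphs with dimension reduction or for connected layer families.

The second result concerns longer steps. Allow one step to exchange up to $s$ symbols, so that $s=1$ gives the usual diameter, and let $B(m)$ be the largest resulting diameter among graphs with at most $ms$ symbols. Theorem~\ref{thm:block} states that
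\[
\left(\tfrac16-o(1)\right)\log^2 m\;\le\;\log B(m)\;\le\;(1+o(1))\log^2 m.
\]
The upper bound is a form of the Kalai--Kleitman argument, and the lower bound shows that this form is optimal up to the constant. The lower bound needs $s$ to be large in terms of $m$. For $s=1$ we do not reach $n^{\Omega(\log n)}$, and we make no claim about polytopes.

Section~\ref{sec:def} gives the definitions and reduces both lower bounds to the construction of connected layer families whose layers are far apart. Section~\ref{sec:phases} builds very long families of this kind, on very many symbols. Section~\ref{sec:square} squares the length of such a family while adding comparatively few symbols, which proves Theorem~\ref{thm:main}. Section~\ref{sec:block} treats long steps. Appendix~\ref{sec:random} contains two standard probabilistic lemmas.

\section{Definitions and Preliminary Constructions}\label{sec:def}

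We use the terminology of~\cite{Kim} and~\cite{BK}.

\begin{definition}
Let $\cA$ be a collection of $d$-subsets of a set of $n$ \emph{symbols}. A \emph{subset partition graph} of dimension $d$ is a connected graph $G$ whose vertices are the parts of a partition of $\cA$. Its diameter is written $\delta(G)$. A set $F$ of symbols is \emph{active} on a vertex if some $d$-set in that vertex contains $F$.
\end{definition}

Not every symbol has to be used. The properties of interest are these.
\begin{itemize}
\item \textbf{dimension reduction:} For $|F|\le d-1$, the vertices on which $F$ is active, if there are any, induce a connected subgraph.
\item \textbf{adjacency:} Two members of $\cA$ with $d-1$ common symbols lie in equal or adjacent vertices.
\item \textbf{strong adjacency:} Adjacency holds, and any two adjacent vertices contain a pair of sets, one in each, with $d-1$ common symbols.
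\item \textbf{endpoint count:} No $(d-1)$-set lies in more than two members of $\cA$.
\end{itemize}

\begin{definition}
For a positive integer $s$, form $G^{(s)}$ from $G$ by joining any two vertices that contain sets $X$ and $Y$, respectively, with $|X\setminus Y|\le s$. The \emph{$s$-step diameter} $\delta_s(G)$ is the diameter of $G^{(s)}$.
\end{definition}

If $G$ has adjacency, then $G^{(1)}=G$ and $\delta_1(G)=\delta(G)$.

When the graph is a path, its vertices $\cL_1,\dots,\cL_T$ are called \emph{layers}. Dimension reduction is then equivalent to the following condition.
\begin{equation}\label{eq:C}\tag{C}
\text{If $t_1\le t\le t_2$, $X\in\cL_{t_1}$, and $Y\in\cL_{t_2}$, then $X\cap Y\subseteq Z$ for some $Z\in\cL_t$.}
\end{equation}
Such a path is a \emph{connected layer family}. We will keep track of how far apart its layers are.

\begin{definition}
Let $s$ be a real number with $0<s\le d$. An \emph{$(n,d,s,T)$-family} is a sequence $\Ln=(\cL_1,\dots,\cL_T)$ of nonempty collections of $d$-subsets of an $n$-set that satisfies~\eqref{eq:C} and the following property.
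\begin{itemize}
\item \textbf{separation:} If $X$ and $Y$ lie in different layers, then $|X\setminus Y|\ge s$.
\end{itemize}
The \emph{density} of $\Ln$ is $d/n$ and its \emph{ratio} is $n/s$.
\end{definition}

Separation forces the layers to be disjoint, and $s$ may always be replaced by $\lceil s\rceil$. Since $|X|=|Y|$, it is enough to check separation for one of the two orders of $X$ and $Y$.

The next lemma supplies the remaining properties at almost no cost. Duplicating symbols to get endpoint count is an idea of H\"ahnle~\cite{Haehnle}, also used in~\cite{BK}. Two extra symbols take the place of the interpolation sets of~\cite{BK}.

\begin{lemma}\label{lem:transfer}
Suppose that an $(n,d,s,T)$-family exists, and let $w\ge2$ be an integer. Then there is a subset partition graph $G$ on $wn+2$ symbols with dimension reduction, strong adjacency, and endpoint count such that $\delta(G)=T$, and $\delta_{s'}(G)=T$ for every positive integer $s'<ws$.
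\end{lemma}

\begin{proof}
Write $\widehat C=[w]\times C$, and let $a$ and $b$ be new symbols. With $\cL_0=\cL_{T+1}=\emptyset$, let $G$ be the path with layers
\[
\cZ_t=\{\widehat C\cup\{a\}:C\in\cL_t\}\cup\{\widehat C\cup\{b\}:C\in\cL_{t-1}\},\qquad 1\le t\le T+1.
\]

Let $F$ be a set of symbols. The indices $t$ for which $F\setminus\{a,b\}\subseteq\widehat C$ for some $C\in\cL_t$ form an interval $I$, by~\eqref{eq:C}. The indices of the layers of $G$ on which $F$ is active form $I\cup(I+1)$, $I$, $I+1$, or $\emptyset$, according as $F\cap\{a,b\}$ is $\emptyset$, $\{a\}$, $\{b\}$, or $\{a,b\}$. This gives dimension reduction.

Now let $F$ be obtained by deleting one element from $\widehat C\cup\{c\}$, where $c\in\{a,b\}$. If $F=\widehat C$, then $F$ lies in exactly two sets, $\widehat C\cup\{a\}$ and $\widehat C\cup\{b\}$, and these are in consecutive layers. Otherwise $F$ determines both $c$ and $C$, because $w\ge2$, so it lies in only one set. This gives endpoint count and adjacency. Any $C\in\cL_t$ links $\cZ_t$ to $\cZ_{t+1}$, so strong adjacency holds too.

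Finally, sets in non-consecutive distinct layers of $G$ come from different layers of $\Ln$, so they differ in at least $ws$ symbols. Hence $G^{(s')}=G$ for $s'<ws$.
\end{proof}

\section{Multiplying the Layers of a Sparse Family}\label{sec:phases}

In this section we fix an $(n,d,s,T)$-family $\Ln$ on $[n]$ of density $\eta=d/n$, and an integer $K\ge2$ such that
\[
\theta:=(K-1)\eta<\tfrac12.
\]
We construct a family $\Mn$ that runs through $\Ln$ once in each of $K$ \emph{phases}. Its ratio exceeds that of $\Ln$ only by a factor $4/(1-2\theta)$. Its density is smaller than $\eta$, so the construction can be repeated.

The steps are as follows.
\begin{enumerate}
\item We work in $[n]^K$ and let each phase run $\Ln$ on its own coordinate. A set from a phase that uses an earlier coordinate then obstructs only a small part of the space.
\item We take two \emph{sides}, which use the coordinates in opposite orders. Two sets from different phases then leave room on at least one side in each phase between them. The meshes of~\cite{EHRR} also use two groups of symbols that evolve in opposite directions.
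\item We give each side a binary \emph{key}, and let the two keys decide which side has to display the current layer of $\Ln$. This is the parity trick from the two-player hat-guessing puzzle.
\end{enumerate}

\subsection{Boxes and sides}

Let $\Omega=[n]^K$. For $0\le i\le K$, an \emph{$i$-box} is a subset of $\Omega$ obtained by fixing the first $i$ coordinates. A set $X\subseteq\Omega$ is
\begin{itemize}
\item \emph{$i$-sparse} if it contains at most a fraction $\eta$ of every $i$-box, and
\item \emph{$i$-narrow} if it meets at most a fraction $i\eta$ of the $i$-boxes.
\end{itemize}
Both properties pass to subsets. An $i$-sparse set is $i'$-sparse for $i'\le i$, and an $i$-narrow set is $i'$-narrow for $i'\ge i$.

From now on $0\le i\le K-1$, so that $i\eta\le\theta$. We need two kinds of sets.
\begin{itemize}
\item An \emph{$i$-filler} meets exactly a fraction $i\eta$ of the $i$-boxes, and contains exactly a fraction $\eta$ of each box that it meets.
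\item An \emph{$i$-carrier} is $(i+1)$-narrow and contains exactly a fraction $\eta$ of every $i$-box.
\end{itemize}
The relevant numbers $i\eta n^i$ and $\eta n^{K-i}$ are integers. A carrier has $dn^{K-1}$ elements, and an $i$-filler has $i\eta\,dn^{K-1}$ elements. Sets of both kinds are $i$-sparse and $(i+1)$-narrow, and an $i$-filler is also $i$-narrow.

The \emph{lift} of $C\subseteq[n]$ to an $i$-box $B$ is $\{x\in B:x_{i+1}\in C\}$. Suppose that $X$ contains exactly a fraction $\eta$ of every $i$-box, and let $1\le t\le T$. Call an $i$-box $B$ \emph{$t$-early} for $X$ if $X\cap B$ is the lift of a set in $\cL_1\cup\dots\cup\cL_t$. Call it \emph{$t$-late} for $X$ if $X\cap B$ is the lift of a set in $\cL_t\cup\dots\cup\cL_T$. We say that $X$ \emph{shows $t$} if at most a fraction $i\eta$ of the $i$-boxes fail to be $t$-early, and at most a fraction $i\eta$ fail to be $t$-late.

A set that shows $t$ is automatically an $i$-carrier. Indeed, it meets only a fraction $\eta$ of the $(i+1)$-boxes inside each $t$-early box, and so at most a fraction $i\eta+\eta$ of all $(i+1)$-boxes.

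\begin{lemma}\label{lem:fill}
A set that is $i$-sparse and $i$-narrow is contained in an $i$-filler. For every $t$, it is also contained in an $i$-carrier that shows $t$.
\end{lemma}

\begin{proof}
Choose exactly a fraction $i\eta$ of the $i$-boxes, including all those that the set meets. Enlarge the set to a fraction $\eta$ of each chosen box. The result is a filler. To get the carrier, add the lift of one member of $\cL_t$ in every box that was not chosen.
\end{proof}

\begin{lemma}\label{lem:interpolate}
Let $X$ and $Y$ be $i$-carriers that show $t_1$ and $t_2$, respectively, where $t_1<t_2$.
\begin{enumerate}
\item If $t_1\le t\le t_2$, then $X\cap Y$ is contained in an $i$-carrier that shows $t$.
\item We have $|X\setminus Y|\ge(1-2\theta)sn^{K-1}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $P$ be the set of $i$-boxes that are not $t_1$-early for $X$, and let $Q$ be the set of those that are not $t_2$-late for $Y$. Each comprises at most a fraction $i\eta$ of the boxes. In a box outside $P\cup Q$, the sets $X$ and $Y$ are lifts of some $C_1\in\cL_{u_1}$ and $C_2\in\cL_{u_2}$ with $u_1\le t_1<t_2\le u_2$.

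For (1), define $Z$ one box at a time.
\begin{itemize}
\item In a box of $P$, let $Z$ agree with $Y$.
\item In a box of $Q\setminus P$, let $Z$ agree with $X$.
\item In any other box, let $Z$ be the lift of a member of $\cL_t$ containing $C_1\cap C_2$. One exists by~\eqref{eq:C}.
\end{itemize}
Then $Z\supseteq X\cap Y$, and $Z$ contains a fraction $\eta$ of each box. Every box outside $P$ is $t$-early for $Z$, and every box outside $Q$ is $t$-late for $Z$. So $Z$ shows $t$.

For (2), there are at least $(1-2\theta)n^i$ boxes outside $P\cup Q$. Each contributes $|C_1\setminus C_2|\,n^{K-i-1}\ge sn^{K-i-1}$ elements to $X\setminus Y$.
\end{proof}

An \emph{$i$-side} is an ordered pair $(X^0,X^1)$ of subsets of $\Omega$, its \emph{components}, of which one is an $i$-carrier and the other is an $i$-filler. Its \emph{key} is the index of the carrier. We regard a side as a subset of $\{0,1\}\times\Omega$.

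The symbol set of $\Mn$ is $\{\bA,\bB\}\times\{0,1\}\times\Omega$. For $1\le j\le K$ and $1\le t\le T$, the layer $\cM_{j,t}$ consists of all sets of symbols such that:
\begin{enumerate}
\item the $\bA$-part is a $(K-j)$-side and the $\bB$-part is a $(j-1)$-side;
\item if the two keys are equal, then the carrier of the $\bA$-part shows $t$;
\item if the two keys are different, then the carrier of the $\bB$-part shows $t$.
\end{enumerate}
The side that is required to show $t$ is the \emph{leader}. We order the layers lexicographically. They are nonempty by Lemma~\ref{lem:fill}, applied to the empty set. Every set in them has
\[
\bigl(2+(K-j)\eta+(j-1)\eta\bigr)dn^{K-1}=(2+\theta)dn^{K-1}
\]
elements.

\subsection{Obtaining dimension reduction}

\begin{proposition}\label{prop:MC}
The family $\Mn$ satisfies~\eqref{eq:C}.
\end{proposition}

\begin{proof}
Let $X\in\cM_{j_1,t_1}$ and $Y\in\cM_{j_2,t_2}$, and let $(j_1,t_1)<(j,t)<(j_2,t_2)$. Put $i_\bA=K-j$ and $i_\bB=j-1$. For $S\in\{\bA,\bB\}$, say that $S$ is \emph{free} if both components of the $S$-part of $X\cap Y$ are $i_S$-sparse and $i_S$-narrow. By Lemma~\ref{lem:fill}, the $S$-part of $X\cap Y$ then extends to an $i_S$-side whose key is whichever we prefer and whose carrier shows $t$.

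We make three observations.
\begin{enumerate}
\item If $j<j_2$, then $\bA$ is free. The $\bA$-components of $X$ are $i_\bA$-sparse because $K-j_1\ge i_\bA$, and those of $Y$ are $i_\bA$-narrow because $K-j_2+1\le i_\bA$. If instead $j=j_2$, then the $\bA$-part of $Y$ is itself an $i_\bA$-side.
\item If $j_1<j$, then $\bB$ is free, by the same argument with $X$ and $Y$ exchanged. If instead $j_1=j$, then the $\bB$-part of $X$ is itself an $i_\bB$-side.
\item If $j_1=j=j_2$ and $X$ and $Y$ have different keys on $S$, then $S$ is free. In this case each $S$-component of $X\cap Y$ lies in an $i_S$-filler belonging to $X$ or to $Y$.
\end{enumerate}
By (1) and (2), each part of $X\cap Y$ always extends to some $i_S$-side.

Suppose that one of $\bA$ and $\bB$ is free. Extend the other part first, in any way. Then extend the free part, choosing its key so that it becomes the leader and choosing its carrier to show $t$. This gives a member of $\cM_{j,t}$ containing $X\cap Y$.

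Suppose that neither is free. Then $j_1=j=j_2$, so $t_1<t<t_2$, and $X$ and $Y$ have the same keys and hence the same leader. Take $X$ and replace the carrier of its leader by the carrier given by Lemma~\ref{lem:interpolate}(1). Again we get a member of $\cM_{j,t}$ containing $X\cap Y$.
\end{proof}

\subsection{Obtaining separation}

\begin{proposition}\label{prop:M}
The family $\Mn$ is a $\bigl(4n^K,\ (2+\theta)dn^{K-1},\ (1-2\theta)sn^{K-1},\ KT\bigr)$-family.
\end{proposition}

\begin{proof}
Only separation remains. Let $X\in\cM_{j_1,t_1}$ and $Y\in\cM_{j_2,t_2}$ with $(j_1,t_1)<(j_2,t_2)$.

If $j_1<j_2$, put $i=K-j_1$. The $\bA$-carrier of $X$ has equally many elements in each $i$-box. The corresponding component of $Y$ is $i$-narrow, so it meets at most a fraction $\theta$ of these boxes. Hence $|X\setminus Y|\ge(1-\theta)dn^{K-1}$.

If $j_1=j_2$ and the keys differ on some side, then a carrier of $X$ corresponds to a filler of $Y$. Comparing their sizes gives $|X\setminus Y|\ge(1-\theta)dn^{K-1}$ again.

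If $j_1=j_2$ and the keys agree, then $t_1<t_2$, and Lemma~\ref{lem:interpolate}(2) applies to the carriers of the leaders. Since $s\le d$, the required bound holds in all three cases.
\end{proof}

\subsection{Iterating}

\begin{theorem}\label{thm:seed}
For every integer $L\ge4$ there is an $(n,d,s,T)$-family with
\[
\frac ns\le2^{3L+4},\qquad \frac{3L^2-L}{2}-L\log L\le\log T\le2L^2,\qquad \log n\le T.
\]
\end{theorem}

\begin{proof}
Start with the $(2^L,1,1,2^L)$-family whose $t$th layer is $\{\{t\}\}$. Apply Proposition~\ref{prop:M} $L$ times. Write $n_\ell$, $\eta_\ell$, and $T_\ell$ for the number of symbols, the density, and the number of layers after $\ell$ applications. For the next application use
\[
K_\ell=\left\lfloor\frac1{L\eta_\ell}\right\rfloor+1,
\]
so that the corresponding value $\theta_\ell$ is at most $1/L$.

Since $\eta_{\ell+1}=\eta_\ell(2+\theta_\ell)/4$ and $(1+\frac1{2L})^L\le2$, we have $2^{-L-\ell}\le\eta_\ell\le2^{1-L-\ell}$ for $\ell\le L$. Therefore
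\[
2\le\frac{2^{L+\ell-1}}{L}\le K_\ell\le2^{L+\ell}.
\]
The bounds on $T=T_L=2^LK_0\cdots K_{L-1}$ follow by multiplication. The final ratio is at most $2^L\cdot4^L(1-2/L)^{-L}\le2^{3L+4}$.

Finally, $\log n_0=L\le T_0-2$. If $\log n_\ell\le T_\ell-2$, then
\[
\log n_{\ell+1}=K_\ell\log n_\ell+2\le T_{\ell+1}-2K_\ell+2\le T_{\ell+1}-2.\qedhere
\]
\end{proof}

The length of this family is quasi-polynomial in its ratio, but tiny compared with its number of symbols. The next section removes that defect.

\section{Squaring a Separated Family}\label{sec:square}

In this section we fix an $(n,d,s,T)$-family $\Ln$ on $[n]$ with $T\ge2$ and $s$ an integer. Let $r=n/s$. We construct a family $\Nn$ with $T^2$ layers by running a whole inner copy of $\Ln$ during each layer of an outer copy. Giving every outer symbol a private inner copy would take about $n^2$ symbols. We use only about $rn$, up to logarithmic factors.

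The steps are as follows.
\begin{enumerate}
\item We attach each inner symbol to a few outer symbols, its \emph{hosts}, so that any $s$ outer symbols serve almost all inner symbols.
\item We record the presence of an inner symbol by writing down a codeword that names the current outer layer. Different codewords overlap only partly. Hence what two different outer layers have in common never looks like a present inner symbol, and it puts no constraint on the inner copy.
\end{enumerate}
The bipartite graph in the first step is a disperser in the sense of Sipser~\cite{Sipser}. Spreading symbols along such a graph is familiar from coding theory~\cite{ABNNR}.

\subsection{Blocks and hosts}

Put
\[
k=\lceil4\ln T\rceil,\qquad D=\lceil r(3\ln r+4)\rceil,\qquad\sigma=\lceil s/2\rceil,\qquad d^*=d-\sigma+1.
\]
By Lemma~\ref{lem:code}, there are sets $W_1,\dots,W_T\subseteq[8k]$ of size $4k$, any two of which share at most $3k$ elements. By Lemma~\ref{lem:disperser}, there are permutations $\pi_1,\dots,\pi_D$ of $[n]$ with the following property.
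\begin{equation}\label{eq:H}\tag{H}
\text{For every $s$-set $R\subseteq[n]$, at most $\sigma-1$ elements $v\in[n]$ have $\pi_i(v)\notin R$ for all $i$.}
\end{equation}

A \emph{block} is a pair $b=(v,i)\in[n]\times[D]$. Its \emph{label} is $v$ and its \emph{host} is $\pi_i(v)$. Each element of $[n]$ is the host of exactly $D$ blocks. The symbol set of $\Nn$ is $[n]\times[D]\times[8k]$. We describe a set $X$ of symbols by its \emph{contents} $X_b\subseteq[8k]$, one for each block $b$.

For $1\le t,u\le T$, the layer $\cN_{t,u}$ consists of all $X$ for which there are $E\in\cL_t$, an $s$-set $R\subseteq E$, and $C\in\cL_u$ such that:
\begin{enumerate}
\item if the host of $b$ is outside $E$, then $X_b=\emptyset$, and otherwise $|X_b|\in\{3k,4k\}$;
\item if the host of $b$ is in $R$, then $X_b\subseteq W_t$;
\item exactly $d^*$ blocks have $|X_b|=4k$, their hosts lie in $R$, and their labels are distinct elements of $C$.
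\end{enumerate}
We call $(E,R,C)$ a \emph{witness} for $X$. The blocks in (3) are \emph{full}, and by (2) their content is $W_t$. Every set in $\Nn$ has $3kDd+kd^*$ elements. We order the layers lexicographically.

\begin{lemma}\label{lem:extend}
Let $E\in\cL_t$ and $C\in\cL_u$, and let $R\subseteq E$ be an $s$-set. Suppose that a set $F$ of symbols satisfies these conditions:
\begin{enumerate}
\item $F_b=\emptyset$ whenever the host of $b$ is outside $E$;
\item $F_b\subseteq W_t$ whenever the host of $b$ is in $R$;
\item at most $d^*$ blocks have $|F_b|>3k$, their hosts lie in $R$, and their labels are distinct elements of $C$.
\end{enumerate}
Then $F$ is contained in a member of $\cN_{t,u}$.
\end{lemma}

\begin{proof}
By~\eqref{eq:H}, at least $d^*$ elements of $C$ are labels of blocks with host in $R$. So the blocks in (3) can be completed to a list of exactly $d^*$ blocks with hosts in $R$ and distinct labels in $C$. Give these blocks the content $W_t$. Enlarge the content of every other block with host in $E$ to size $3k$, staying inside $W_t$ when the host is in $R$.
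\end{proof}

Taking $F=\emptyset$ shows that every layer of $\Nn$ is nonempty.

\subsection{Obtaining dimension reduction}

\begin{proposition}\label{prop:NC}
The family $\Nn$ satisfies~\eqref{eq:C}.
\end{proposition}

\begin{proof}
Let $X\in\cN_{t_1,u_1}$ and $Y\in\cN_{t_2,u_2}$ have witnesses $(E_1,R_1,C_1)$ and $(E_2,R_2,C_2)$. Let $(t_1,u_1)<(t,u)<(t_2,u_2)$, and put $F=X\cap Y$. A block with $|F_b|>3k$ must be full in both $X$ and $Y$.

\begin{itemize}
\item Case 1: Suppose $t_1<t_2$.

Since $|W_{t_1}\cap W_{t_2}|\le3k$, no block has $|F_b|>3k$. Every block with $F_b\ne\emptyset$ has its host in $E_1\cap E_2$, and $|E_1\cap E_2|\le d-s$ by separation. Use~\eqref{eq:C} to choose $E\in\cL_t$ containing $E_1\cap E_2$. Choose an $s$-set $R\subseteq E\setminus(E_1\cap E_2)$ and any $C\in\cL_u$. The blocks with host in $R$ are empty in $F$, so Lemma~\ref{lem:extend} applies.

\item Case 2: Suppose $t_1=t=t_2$.

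Then $u_1<u<u_2$. Use~\eqref{eq:C} to choose $C\in\cL_u$ containing $C_1\cap C_2$, and take $E=E_1$ and $R=R_1$. Conditions (1) and (2) of Lemma~\ref{lem:extend} hold because $F\subseteq X$. The blocks with $|F_b|>3k$ are full in $X$, so there are at most $d^*$ of them, with hosts in $R$ and distinct labels in $C_1$. They are also full in $Y$, so their labels lie in $C_1\cap C_2\subseteq C$. Thus condition (3) holds as well.
\end{itemize}
In both cases $F$ is contained in a member of $\cN_{t,u}$.
\end{proof}

\subsection{Obtaining separation}

\begin{proposition}\label{prop:N}
The family $\Nn$ is an $\bigl(8kDn,\ 3kDd+kd^*,\ ks/2,\ T^2\bigr)$-family. In particular its ratio is $16Dr$.
\end{proposition}

\begin{proof}
Only separation remains. Take $X$ and $Y$ in different layers, with notation as in the previous proof. Since $s-\sigma+1\ge s/2$, it is enough to find $s-\sigma+1$ full blocks of $X$ that have $|X_b\cap Y_b|\le3k$. Each of them contributes at least $k$ elements to $X\setminus Y$.

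If $t_1\ne t_2$, then all $d^*\ge s-\sigma+1$ full blocks of $X$ qualify.

If $t_1=t_2$, then $u_1\ne u_2$ and so $|C_1\setminus C_2|\ge s$. All but $\sigma-1$ elements of $C_1$ are labels of full blocks of $X$. Hence at least $s-\sigma+1$ full blocks of $X$ have labels outside $C_2$. These blocks are not full in $Y$, so they qualify.
\end{proof}

\subsection{Iterating}

Each squaring roughly doubles the logarithm of the ratio, and multiplies the number of symbols by roughly the old ratio. After many squarings, the number of symbols in the starting family no longer matters.

\begin{proposition}\label{prop:iterate}
For all integers $L\ge20$ and $j\ge0$, there is a connected layer family with $n_j$ symbols and $T_j$ layers, where
\[
\log n_j\le2^{2L^2}+5L\,2^j\qquad\text{and}\qquad\log T_j\ge L^2\,2^j.
\]
\end{proposition}

\begin{proof}
Start with the family of Theorem~\ref{thm:seed}. Since $L\ge20$, it has $L^2\le\log T_0\le2L^2$ and $\log n_0\le2^{2L^2}$. Apply Proposition~\ref{prop:N} repeatedly, rounding $s$ up to an integer before each application. Then $\log T_j=2^j\log T_0$, which gives the second bound. Write $r_j$, $k_j$, and $D_j$ for the values of $r$, $k$, and $D$ used to pass from family $j$ to family $j+1$.

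Define $\rho_0=3L+4$ and $\rho_{j+1}=2\rho_j+\log\rho_j+7$. If $\log r_j\le\rho_j$, then
\[
D_j\le r_j(3\ln r_j+5)\le8\rho_j2^{\rho_j},
\]
and so $\log r_{j+1}\le\log(16D_jr_j)\le\rho_{j+1}$. By induction, these estimates hold for all $j$.

Put $\psi_j=\rho_j+\log\rho_j+9$. Since $\rho_{j+1}\le4\rho_j$, we have
\[
\psi_{j+1}\le2\rho_j+2\log\rho_j+18=2\psi_j.
\]
Also $\psi_0\le4L$, because $L\ge20$. Hence $\log(8D_j)\le\psi_j\le4L\,2^j$. Moreover $k_j\le8L^22^j$, so $\log k_j\le L\,2^j$. Therefore
\[
\log n_{j+1}=\log n_j+\log(8k_jD_j)\le\log n_j+5L\,2^j,
\]
and summing gives the first bound.
\end{proof}

\begin{theorem}\label{thm:main}
For every sufficiently large $n$, there is a subset partition graph on $n$ symbols with dimension reduction, strong adjacency, and endpoint count whose diameter is at least
\[
n^{\frac1{30}\sqrt{\log\log n}}.
\]
The graph is a path, so the same bound holds for connected layer families.
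\end{theorem}

\begin{proof}
Let $L=\bigl\lfloor\sqrt{(\log\log n-2)/2}\bigr\rfloor$, so that $2^{2L^2}\le\frac14\log n$. Let $j$ be the largest integer with $10L\,2^j\le\log n$. For large $n$ we have $L\ge20$ and $j\ge0$. Proposition~\ref{prop:iterate} gives a family with $n_j\le n^{3/4}$ and
\[
\log T_j\ge L^22^j>\frac L{20}\log n.
\]
Lemma~\ref{lem:transfer} with $w=2$ turns it into a graph with the three properties, diameter $T_j$, and $2n_j+2\le n$ symbols. Since $20\sqrt2<30$, we have $L/20\ge\frac1{30}\sqrt{\log\log n}$ for large $n$.
\end{proof}

In particular, the length of connected layer families is not polynomially bounded, and H\"ahnle's conjectured bound $d(n-1)$ fails.

\section{Steps That Exchange Many Symbols}\label{sec:block}

For real $m\ge2$, let $B(m)$ be the supremum of $\delta_s(G)$, taken over all positive integers $s$ and all subset partition graphs $G$ on at most $ms$ symbols with dimension reduction, strong adjacency, and endpoint count. Theorem~\ref{thm:seed} will give a lower bound for $B(m)$. For the upper bound we adapt the halving argument of Kalai and Kleitman~\cite{KK}. That argument gains one common symbol per round, and we need to gain a number proportional to $s$.

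The induction requires sets of different sizes. Call a sequence of nonempty collections of sets \emph{$s$-spread} if it satisfies~\eqref{eq:C} and $|X\setminus Y|\ge s$ for all $X$ and $Y$ in different layers. Let $\phi(m)$ be the supremum, over real $s>0$, of the number of layers of an $s$-spread sequence on at most $ms$ symbols. The function $\phi$ is nondecreasing. Two layers require at least $2s$ symbols, so $\phi(m)=1$ for $0\le m<2$.

\begin{lemma}\label{lem:recurrence}
Let $0<\epsilon\le\frac14$ and $\gamma=\frac{1+\epsilon}{2(1-\epsilon)}$. For $m\ge2$,
\[
\phi(m)\le2\phi(\gamma m)+\phi\bigl(m-\epsilon^3/m\bigr).
\]
\end{lemma}

\begin{proof}
Let $(\cL_1,\dots,\cL_T)$ be $s$-spread on at most $ms$ symbols. Starting with $U=\emptyset$, process the layers from left to right. As long as the current layer has a set $X$ with $|X\setminus U|\ge\epsilon s$, \emph{select} such a set and replace $U$ by $U\cup X$. Stop as soon as $|U|>(1+\epsilon)ms/2$. At most $m/\epsilon$ sets are selected.

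Let $U^-$ be the value of $U$ at the end of the last layer that was processed completely. Every set in a completely processed layer has fewer than $\epsilon s$ elements outside $U^-$. Intersecting these sets with $U^-$ therefore gives a $(1-\epsilon)s$-spread sequence on at most $(1+\epsilon)ms/2=\gamma m(1-\epsilon)s$ symbols. So at most $\phi(\gamma m)$ layers are processed completely.

We may thus assume that the process stops in some layer $i$, with $i-1\le\phi(\gamma m)$. Likewise, we may assume that the same process run from right to left stops in some layer $j$, with $T-j\le\phi(\gamma m)$ and with final set $U'$. If $i>j$, then $T\le2\phi(\gamma m)$.

Suppose $i\le j$. We have $|U\cap U'|>\epsilon ms$, and each of $U$ and $U'$ is a union of at most $m/\epsilon$ selected sets. Hence some set selected from the left and some set selected from the right have an intersection $F$ with
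\[
|F|\ge\frac{\epsilon ms}{(m/\epsilon)^2}=\frac{\epsilon^3s}{m}.
\]
By~\eqref{eq:C}, $F$ is active on layers $i,\dots,j$. In these layers, keep only the sets that contain $F$, and delete $F$ from each of them. The result is $s$-spread on at most $(m-\epsilon^3/m)s$ symbols. So $j-i+1\le\phi(m-\epsilon^3/m)$, and the lemma follows.
\end{proof}

\begin{proposition}\label{prop:upper}
As $m\to\infty$, we have $\log\phi(m)\le(1+o(1))\log^2m$.
\end{proposition}

\begin{proof}
Fix $\epsilon$, and apply Lemma~\ref{lem:recurrence} repeatedly to its last term. Each application lowers the argument by at least $\epsilon^3/m$, so the argument drops below $2$ after at most $m^2/\epsilon^3$ applications. Hence
\[
\phi(m)\le1+2\epsilon^{-3}m^2\phi(\gamma m)\le3\epsilon^{-3}m^2\phi(\gamma m).
\]
With $\lambda=\log(1/\gamma)>0$, iterating this inequality gives
\[
\log\phi(m)\le\sum_{0\le h\le(\log m)/\lambda}\bigl(2(\log m-h\lambda)+\log(3\epsilon^{-3})\bigr)=\frac{\log^2m}{\lambda}+O_\epsilon(\log m).
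\]
Finally, $\lambda\to1$ as $\epsilon\to0$.
\end{proof}

\begin{theorem}\label{thm:block}
As $m\to\infty$,
\[
\left(\tfrac16-o(1)\right)\log^2m\le\log B(m)\le(1+o(1))\log^2m.
\]
The upper bound uses only dimension reduction. The lower bound is attained for every $s$ that is sufficiently large in terms of $m$.
\end{theorem}

\begin{proof}
Let $G$ have dimension reduction and at most $ms$ symbols. Choose an endpoint of a diameter of $G^{(s)}$, and let $\cL_t$ be the union of the vertices at distance $t$ from it in $G^{(s)}$. A connected subgraph of $G$ meets an interval of these distance classes, so~\eqref{eq:C} holds. Sets whose classes differ by at least two have $|X\setminus Y|>s$. Thus $\cL_0,\cL_2,\cL_4,\dots$ is $s$-spread, and $\delta_s(G)<2\phi(m)$. Proposition~\ref{prop:upper} gives the upper bound.

For the lower bound, let $L$ be the largest integer with $2^{3L+5}\le m$, and take the $(n_0,d_0,s_0,T)$-family of Theorem~\ref{thm:seed}. Given an integer $s\ge n_0$, apply Lemma~\ref{lem:transfer} with $w=\lfloor s/s_0\rfloor+1\ge2$. Since $s<ws_0$, the resulting graph has $s$-step diameter $T$. Its number of symbols is
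\[
wn_0+2\le2^{3L+4}s+n_0+2\le ms.
\]
As $L=(\frac13-o(1))\log m$, we get $\log T\ge(\frac32-o(1))L^2=(\frac16-o(1))\log^2m$.
\end{proof}

Theorem~\ref{thm:block} shows that any substantial improvement of the Kalai--Kleitman bound for these abstractions must fail for long steps. Whether diameter $n^{\Omega(\log n)}$ occurs for $s=1$ remains open. The rate in Theorem~\ref{thm:main} is limited by the passage from $n$ to $4n^K$ symbols in Proposition~\ref{prop:M}, which forces $L=O(\sqrt{\log\log n})$. We also have not shown that either lower bound can be attained by normal simplicial complexes.

\appendix

\section{Random sets and random permutations}\label{sec:random}

Both lemmas are standard first-moment arguments. We include them to fix the constants used in Section~\ref{sec:square}.

\begin{lemma}\label{lem:code}
Let $T\ge2$ and $k\ge4\ln T$ be integers. There are $4k$-subsets $W_1,\dots,W_T$ of $[8k]$ such that $|W_t\cap W_{t'}|\le3k$ whenever $t\ne t'$.
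\end{lemma}

\begin{proof}
Split $[8k]$ into $4k$ pairs, and let each $W_t$ take one element from each pair, independently and uniformly. For $t\ne t'$, the size of $W_t\cap W_{t'}$ is a sum of $4k$ independent fair bits. By Hoeffding's inequality~\cite{Hoeffding}, a sum of $N$ such bits exceeds $N/2+x$ with probability at most $e^{-2x^2/N}$. So the intersection is too large with probability at most $e^{-k/2}\le T^{-2}$. There are fewer than $T^2$ pairs $\{t,t'\}$.
\end{proof}

\begin{lemma}\label{lem:disperser}
Let $1\le s\le n$ be integers, and put $r=n/s$ and $\sigma=\lceil s/2\rceil$. For every integer $D\ge r(3\ln r+4)$, there are permutations $\pi_1,\dots,\pi_D$ of $[n]$ that satisfy~\eqref{eq:H}.
\end{lemma}

\begin{proof}
Choose the permutations independently and uniformly. If~\eqref{eq:H} fails, then there are an $s$-set $R$ and a $\sigma$-set $S$ with $\pi_i(S)\cap R=\emptyset$ for all $i$. For a given $R$ and $S$, this has probability at most
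\[
(1-s/n)^{\sigma D}\le e^{-\sigma D/r}\le(e^4r^3)^{-\sigma}.
\]
Since $s\le2\sigma$, the number of pairs $(R,S)$ is
\[
\binom ns\binom n\sigma\le(er)^s(2er)^\sigma\le(2e^3r^3)^\sigma.
\]
So~\eqref{eq:H} fails with probability at most $(2/e)^\sigma<1$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AD} I. Adler and G. B. Dantzig, Maximum diameter of abstract polytopes, \emph{Math. Programming Stud.} 1 (1974), 20--40.

\bibitem{ABNNR} N. Alon, J. Bruck, J. Naor, M. Naor, and R. M. Roth, Construction of asymptotically good low-rate error-correcting codes through pseudo-random graphs, \emph{IEEE Trans. Inform. Theory} 38 (1992), 509--516.

\bibitem{BM} B. Benedetti and G. Menara, Diameter bounds for complexes that are close to flag or close to normal, arXiv:2611.08071.

\bibitem{BK} T. C. Bogart and E. D. Kim, Superlinear subset partition graphs with dimension reduction, strong adjacency, and endpoint count, arXiv:1409.7133.

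\bibitem{CW} Y. Chen and A. Wiebe, Non-realizability of 4091 topological prismatoids, arXiv:2611.38348.

\bibitem{EHRR} F. Eisenbrand, N. H\"ahnle, A. Razborov, and T. Rothvo\ss, Diameter of polyhedra: limits of abstraction, \emph{Math. Oper. Res.} 35 (2010), 786--794.

\bibitem{Haehnle} N. H\"ahnle, Constructing subset partition graphs with strong adjacency and end-point count properties, preprint, 2012.

\bibitem{Hoeffding} W. Hoeffding, Probability inequalities for sums of bounded random variables, \emph{J. Amer. Statist. Assoc.} 58 (1963), 13--30.

\bibitem{Polymath} G. Kalai, Polymath 3: Polynomial Hirsch Conjecture, blog post and discussion, 2010.

\bibitem{KK} G. Kalai and D. J. Kleitman, A quasi-polynomial bound for the diameter of graphs of polyhedra, \emph{Bull. Amer. Math. Soc.} 26 (1992), 315--316.

\bibitem{Kim} E. D. Kim, Polyhedral graph abstractions and an approach to the Linear Hirsch Conjecture, arXiv:1103.3362.

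\bibitem{Larman} D. G. Larman, Paths on polytopes, \emph{Proc. London Math. Soc.} 20 (1970), 161--178.

\bibitem{LGY} T. Liu, D. Ge, and Y. Ye, A curved-path refinement of the Kalai--Kleitman diameter bound, arXiv:2609.33434.

\bibitem{SantosCounter} F. Santos, A counterexample to the Hirsch conjecture, \emph{Ann. of Math.} 176 (2012), 383--412.

\bibitem{SantosSurvey} F. Santos, Recent progress on the combinatorial diameter of polytopes and simplicial complexes, \emph{TOP} 21 (2013), 426--460.

\bibitem{Sipser} M. Sipser, Expanders, randomness, or time versus space, \emph{J. Comput. System Sci.} 36 (1988), 379--383.

\bibitem{Todd} M. J. Todd, An improved Kalai--Kleitman bound for the diameter of a polyhedron, \emph{SIAM J. Discrete Math.} 28 (2014), 1944--1947.

\end{thebibliography}

\end{document}
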